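# Relaxation complexity is not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relaxation complexity $\operatorname{rc}(X)$ of a finite set $X\subseteq\mathbb Z^d$ is the least number of linear inequalities whose integer solutions are exactly the points of $X$. Its variant $\operatorname{rc}_{\mathbb Q}(X)$ allows only rational coefficients. Kaibel and Weltge asked whether these numbers can be computed. We prove that neither can. This holds for sets of $0/1$ vectors, and it also holds for integer sets in one fixed dimension. Consequently, the coefficients needed in an integer programming formulation with the fewest constraints admit no computable bound. We also prove that $\operatorname{rc}(X)$ is always attained with real algebraic coefficients, and deduce that deciding $\operatorname{rc}(X)\le k$ is exactly as hard as the halting problem.

## 1. Introduction

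Let $X\subseteq\mathbb Z^d$ be nonempty, finite and *lattice-convex*, meaning $\operatorname{conv}(X)\cap\mathbb Z^d=X$. A *relaxation* of $X$ is a system of linear inequalities and equations whose set of integer solutions is $X$. The least number of inequalities in a relaxation is $\operatorname{rc}(X)$. Requiring rational coefficients gives $\operatorname{rc}_{\mathbb Q}(X)\ge\operatorname{rc}(X)$.

Kaibel and Weltge [7, 12] introduced these parameters and raised three general questions, formulated in [5] as follows.

- (Q1) Is $\operatorname{rc}(X)\ge\dim X+1$?
- (Q2) Is $\operatorname{rc}(X)=\operatorname{rc}_{\mathbb Q}(X)$?
- (Q3) Are $\operatorname{rc}(X)$ and $\operatorname{rc}_{\mathbb Q}(X)$ computable?

### Previous results

Averkov and Schymura [5] answered (Q1) and (Q2) positively for $d\le4$. Aprile, Averkov, Di Summa and Hojny [1] answered both negatively for $d\ge5$. Averkov, Keil and Weltge [4] recently showed that $\operatorname{rc}(\{0,e_1,\dots,e_d\})=\Theta(\log d)$, matching the lower bound of [5].

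For (Q3), Weltge [12] proved computability for $d=2$. Averkov and Schymura [5] proved it for $d=3$. They also proved it in every dimension when $X$ meets all residue classes modulo $2$, has large lattice width, or has an integer point in the interior of its convex hull. Averkov, Hojny and Schymura [2] gave a polynomial-time algorithm for $d=2$ and computable upper bounds converging to $\operatorname{rc}_{\mathbb Q}(X)$. They also showed that finitely many excluded points need not certify the value of $\operatorname{rc}(X)$. The general question was left open [2, 3].

### New results

We answer (Q3) negatively for both parameters.

**Theorem 1.** From a polynomial $D\in\mathbb Z[x_1,\dots,x_\nu]$ one can compute integers $d,k$ and a full-dimensional set $X\subseteq\{0,1\}^d$ such that
$$
\operatorname{rc}(X)=\operatorname{rc}_{\mathbb Q}(X)=
\begin{cases}k&\text{if $D$ has a zero in positive integers,}\\ k+1&\text{otherwise.}\end{cases}
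$$

The Davis–Putnam–Robinson–Matiyasevich theorem [11] says that every recursively enumerable set $S$ of positive integers has the form
$$
S=\{n\ge 1:\ D(n,x_2,\dots,x_\nu)=0\text{ for some positive integers }x_2,\dots,x_\nu\}\tag{1}
$$
with an integer polynomial $D$. In particular, the alternative in Theorem 1 is undecidable. The next theorem fixes both the dimension and the number of inequalities.

**Theorem 2.** For every recursively enumerable set $S$ of positive integers there are $d,k$ and sets $X',X'',X'''\subseteq\{0,1\}^d$ with the following property. For each $n\ge1$, the set
$$X_n=X'\cup(X''+ne_1)\cup(X'''+ne_2)$$
is full-dimensional and lattice-convex, and $\operatorname{rc}(X_n)=\operatorname{rc}_{\mathbb Q}(X_n)$ equals $k$ if $n\in S$ and $k+1$ otherwise. In particular, there is a fixed dimension in which neither parameter is computable.

Irrational coefficients can be necessary [1], so it is not obvious that a true statement $\operatorname{rc}(X)\le k$ always has a finite proof. We show that it does.

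**Theorem 3.** Every nonempty finite lattice-convex set $X$ has a relaxation with $\operatorname{rc}(X)$ inequalities and real algebraic coefficients. The set of pairs $(X,k)$ with $\operatorname{rc}(X)\le k$ is recursively enumerable.

### The idea

Suppose two inequalities must together exclude the integer points of a ray, one excluding an initial segment and the other the rest. The place where they take over from each other is an integer of unbounded size. We use these integers as unknowns. The place where an inequality crosses a ray is a ratio of two of its coefficients, so *linear* conditions on the coefficients can impose *polynomial* conditions on the unknowns.

Section 2 shows that a set of $0/1$ vectors can force prescribed strict linear conditions on each inequality of a smallest relaxation. Section 3 chooses conditions that encode a Diophantine equation. Section 4 proves Theorem 3, and Section 5 gives consequences.

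We write inequalities as $F\ge0$ and say that $F$ *cuts* a point $x$ if $F(x)<0$.

## 2. Covering problems and their realization

Let $T$ and $I$ be nonempty finite sets. Let $\Lambda$ be the free abelian group with basis $p_t$ $(t\in T)$ and $u_i$ $(i\in I)$, and put $\Lambda_{\mathbb R}=\Lambda\otimes\mathbb R$. Define a linear function $\deg$ by $\deg p_t=1$ and $\deg u_i=0$. Put
$$
U=\Big\{\sum_{i\in I} y_iu_i:\ y_i\in\mathbb Z_{\ge0}\Big\},\qquad Y=\{p_t+y:\ t\in T,\ y\in U\}.
$$

A *covering problem* consists of these data, a finite set $J$, and a nonempty finite list $\Xi_j$ of vectors in $\Lambda$ for each $j\in J$, subject to two requirements:

- (P1) Every vector in $\Xi_j$ has nonnegative degree.
- (P2) For each $j$, some linear function is positive on all of $\Xi_j$.

We call a family $(f_j)_{j\in J}$ of linear functions on $\Lambda_{\mathbb R}$

- *admissible* if $f_j>0$ on $\Xi_j$ for all $j$;
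- *weakly admissible* if $f_j\ge0$ on $\Xi_j$ for all $j$;
- *covering* if every point of $Y$ is cut by some $f_j$;
- *bounding* if there is a partition $J=J_1\sqcup J_2$ such that, for each $\sigma\in\{1,2\}$, every nonzero vector of $\operatorname{cone}\{u_i:i\in I\}$ is cut by some $f_j$ with $j\in J_\sigma$.

**Proposition 4.** From a covering problem one can compute $d,k$ and a full-dimensional set $X\subseteq\{0,1\}^d$ with the following properties.

(a) We have $\operatorname{rc}(X)\ge k$. If equality holds, there is an admissible covering family.

(b) If there is a rational, weakly admissible, bounding family, then $\operatorname{rc}_{\mathbb Q}(X)\le k+1$. If such a family is also covering, then $\operatorname{rc}_{\mathbb Q}(X)\le k$.

The proof occupies the rest of this section.

### 2.1. An enlarged lattice

Add two new symbols $\circ_1,\circ_2$, and call the elements of $J\cup\{\circ_1,\circ_2\}$ *classes*. Let both $\Xi_{\circ_1}$ and $\Xi_{\circ_2}$ list all the basis vectors $p_t,u_i$.

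Let $\rho$ range over the positions in all the lists. Thus $\rho$ has a class and a vector $\xi_\rho\in\Lambda$. For each $\rho$, choose an integer $r_\rho\ge\max\{2,\|\xi_\rho\|_\infty\}$ and sets $Z_\rho,V_\rho$ of new symbols with
$$|Z_\rho|=r_\rho,\qquad |V_\rho|=r_\rho+\deg\xi_\rho .$$
All these sets are disjoint, and $W$ denotes their union. Fix distinct $z_\rho^1,z_\rho^2\in Z_\rho$ and distinct $v_\rho^1,v_\rho^2\in V_\rho$.

Let $\widehat\Lambda$ be the quotient of $\Lambda\oplus\mathbb Z^W$ by the subgroup generated by the vectors
$$R_\rho=\xi_\rho+\sum_{z\in Z_\rho}z-\sum_{v\in V_\rho}v .$$
Each relation $R_\rho=0$ eliminates its own generator $v_\rho^1$, so $\widehat\Lambda$ is free. A nonzero combination of the $R_\rho$ involves at least four elements of $W$. Hence $\Lambda$ embeds in $\widehat\Lambda$, and the elements of $W$ are distinct in $\widehat\Lambda$ and lie outside $\Lambda$.

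A linear function $f$ on $\widehat\Lambda_{\mathbb R}$ is the same as a linear function on $\Lambda_{\mathbb R}$ together with values on $W$ that satisfy
$$f(\xi_\rho)=\sum_{v\in V_\rho}f(v)-\sum_{z\in Z_\rho}f(z)\qquad\text{for all }\rho.\tag{2}$$
In particular, $\deg$ extends to $\widehat\Lambda$ with $\deg w=1$ for $w\in W$.

Let $K\subseteq\widehat\Lambda_{\mathbb R}$ be the cone generated by all $p_t$, $u_i$ and $w\in W$. It is rational and full-dimensional, and it has at most $N=2^{|T|+|I|+|W|}$ facets.

**Lemma 5.** The set of points of $K\cap\widehat\Lambda$ of degree $1$ is $Y\cup(W+U)$.

*Proof.* Write such a point in terms of the generators twice: once with nonnegative real coefficients $\lambda$, and once with integer coefficients $m$. Then $\lambda-m=\sum_\rho\theta_\rho R_\rho$ for some real $\theta_\rho$. Modulo $1$, we have $\lambda_z\equiv\theta_\rho$ on $Z_\rho$ and $\lambda_v\equiv-\theta_\rho$ on $V_\rho$.

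If some $\theta_\rho$ is not an integer, then $\lambda_{z_\rho^\sigma}+\lambda_{v_\rho^\sigma}\ge1$ for $\sigma=1,2$. The degree is then at least $2$, a contradiction. So $\lambda$ is integral, and the point lies in $Y\cup(W+U)$. The reverse inclusion is clear. ∎

**Lemma 6.** Every rational linear function $g\ge0$ on $K$ is a sum $g_1+g_2$ of rational linear functions that are nonnegative on $K$, where $g_\sigma$ vanishes on $Z_\rho$ for every $\rho$ of class $\circ_\sigma$.

*Proof.* Let $\rho$ have class $\circ_2$. Since $\xi_\rho\in K$, equation (2) gives a rational $\mu_\rho\in[0,1]$ with
$$\sum_{z\in Z_\rho}g(z)=\mu_\rho\sum_{v\in V_\rho}g(v).$$
For these $\rho$, put $g_1=g$ on $Z_\rho$ and $g_1=\mu_\rho g$ on $V_\rho$. Put $g_1=0$ on all other generators. Then $g_1$ satisfies (2), and $0\le g_1\le g$ on the generators. Take $g_2=g-g_1$. ∎

### 2.2. The set $X$

Choose $s\ge3$ such that
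$$k:=|J|+2N+2s\le2^{s-2}.$$
We work in the affine lattice
$$\mathbb L=\{x\in\widehat\Lambda:\deg x=1\}\times\mathbb Z^s,$$
whose points we write as $(x,\eta)$.

Introduce $k$ indices, called *rows*, each of which has a class:

- the elements $j\in J$, where row $j$ has class $j$;
- $N$ *cone rows* of class $\circ_1$ and $N$ cone rows of class $\circ_2$;
- one *cube row* of class $\circ_1$ for each of the $2s$ facets of $[0,1]^s$.

Give the rows distinct labels $h_j\in\{0,1\}^s$ of even weight, so that the label of each cube row lies on its facet. This is possible because each facet has $2^{s-2}$ vertices of even weight. The *holes* of row $j$ form the nonempty set
$$H_j=\{(z,h_j):\ z\in Z_\rho,\ \rho\text{ has the same class as }j\}.$$
Define
$$X=\big(W\times\{0,1\}^s\big)\setminus\bigcup_jH_j\ \subseteq\ \mathbb L .$$

The relations of class $\circ_1$ show that $W$ spans $\widehat\Lambda_{\mathbb R}$. So $W$ affinely spans the hyperplane $\deg=1$. The vertices of odd weight affinely span $\mathbb R^s$, and $X$ contains their product with $W$. Hence $X$ is full-dimensional.

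**Coordinates.** We now identify $\mathbb L$ with some $\mathbb Z^d$ so that $X\subseteq\{0,1\}^d$. Since $|V_\rho|\ge|Z_\rho|\ge\|\xi_\rho\|_\infty$, there are $0/1$ vectors $\beta(w)\in\Lambda$, for $w\in W$, with
$$\sum_{v\in V_\rho}\beta(v)-\sum_{z\in Z_\rho}\beta(z)=\xi_\rho\qquad\text{for all }\rho .\tag{3}$$
For each $\rho$, choose a spanning tree of the complete bipartite graph on $Z_\rho$ and $V_\rho$. Let $\mathcal E$ be the set of all edges of these trees, and let $\chi(w)\in\{0,1\}^{\mathcal E}$ indicate the edges at $w$.

Map $\Lambda\oplus\mathbb Z^W$ to $\Lambda\oplus\mathbb Z^{\mathcal E}$ by the identity on $\Lambda$ and by $w\mapsto(\beta(w),\chi(w))$. This map sends every $R_\rho$ to zero. It is surjective, because the $\chi(w)$ generate $\mathbb Z^{\mathcal E}$, as one sees by removing leaves one at a time. The free groups $\widehat\Lambda$ and $\Lambda\oplus\mathbb Z^{\mathcal E}$ have the same rank, so the induced map between them is an isomorphism.

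In these coordinates $W$ consists of $0/1$ vectors, and $\deg$ is an integer linear form with coefficient $1$ at each $p_t$. Deleting the coordinate of one $p_t$ gives the required identification.

**Remark 7.** The bound $r_\rho\ge\|\xi_\rho\|_\infty$ serves only to make the coordinates $0/1$. Suppose we replace a vector $\xi_\rho$ with class in $J$ by $\xi_\rho+nu_i$, and (P2) still holds. We can keep $W$, the rows, the labels and the trees, and restore (3) by adding $nu_i$ to $\beta(v_\rho^1)$. Then $d$ and $k$ do not change. The set $X$ changes only in that the points over $v_\rho^1$ move by $n$ times the unit vector of the coordinate $u_i$. The proofs of (a) and (b) below apply unchanged to this set.

### 2.3. Proof of Proposition 4(a)

The first step is a hiding-set argument in the sense of [7]. Let $F$ be an affine function that is nonnegative on $X$, and let $(z,h)$ and $(z',h')$ be holes of different rows. Choose a coordinate in which $h$ and $h'$ differ, and flip it in both. This gives vertices $\tilde h,\tilde h'$ of odd weight with $\tilde h+\tilde h'=h+h'$. Therefore
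$$F(z,h)+F(z',h')=F(z,\tilde h)+F(z',\tilde h')\ge0 .$$
So $F$ cuts holes of at most one row, and $\operatorname{rc}(X)\ge k$.

Suppose a relaxation has exactly $k$ inequalities. It has no nontrivial equations, since $X$ is full-dimensional. By the preceding paragraph, we can index the inequalities $F_j\ge0$ by the rows so that $F_j$ cuts every point of $H_j$.

Absorbing constants into multiples of $\deg$, write $F_j(x,\eta)=f_j(x)+\lambda_j\cdot\eta$ with $f_j$ linear. Let $\rho$ have the same class as $j$. By (P1), there is $V'\subseteq V_\rho$ with $|V'|=|Z_\rho|$. Equation (2) gives
$$
f_j(\xi_\rho)=\sum_{v\in V'}F_j(v,h_j)+\sum_{v\in V_\rho\setminus V'}F_j(v,0)-\sum_{z\in Z_\rho}F_j(z,h_j)>0,
$$
because the first two sums run over points of $X$ and the last runs over holes of $j$.

Thus $(f_j)_{j\in J}$, restricted to $\Lambda_{\mathbb R}$, is admissible. For cone rows and cube rows, $f_j$ is positive on every $p_t$ and $u_i$, and hence on $Y$. Every point of $Y\times\{0\}$ lies in $\mathbb L\setminus X$, so it must be cut by a row in $J$. The family is therefore covering. ∎

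### 2.4. Proof of Proposition 4(b)

Given a linear function $f$ on $\Lambda_{\mathbb R}$ and $\sigma\in\{1,2\}$, define an extension $f^\sigma$ to $\widehat\Lambda_{\mathbb R}$ by
$$
f^\sigma(v_\rho^\sigma)=\max\{f(\xi_\rho),0\},\qquad f^\sigma(z_\rho^\sigma)=\max\{-f(\xi_\rho),0\}
$$
for all $\rho$, and $f^\sigma=0$ on the rest of $W$. This satisfies (2) and is nonnegative on $W$. It vanishes on $Z_\rho$ whenever $f(\xi_\rho)\ge0$.

First let $(f_j)_{j\in J}$ be rational, weakly admissible, bounding and covering.

**Step 1: a relaxation of $W\times\{0,1\}^s$.** Assign a rational affine function $F_j$ to every row as follows.

- For $j\in J_\sigma$, take $F_j(x,\eta)=f_j^\sigma(x)$.
- For each facet inequality $g\ge0$ of $K$, apply Lemma 6 and assign $g_1$ and $g_2$ to new cone rows of classes $\circ_1$ and $\circ_2$. Assign $0$ to unused cone rows.
- To a cube row assign the function $\eta_\alpha$ or $1-\eta_\alpha$ that vanishes on its facet.

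Each $F_j$ is nonnegative on $W\times\{0,1\}^s$ and zero on $H_j$. Let $P$ be the polyhedron defined by these inequalities in the affine span of $\mathbb L$. The cone rows say that $x\in K$, and the cube rows say that $\eta\in[0,1]^s$.

A recession direction $(x,\eta)$ of $P$ has $\eta=0$, $x\in K$ and $\deg x=0$. Thus $x\in\operatorname{cone}\{u_i\}$, and the bounding property gives $x=0$. Hence $P$ is bounded.

Let $(x,\eta)\in P\cap\mathbb L$. The family is covering, so $x\notin Y$. By Lemma 5, $x=w+y$ with $w\in W$ and $y\in U$. Choose $\sigma$ such that $w$ is none of the $z_\rho^\sigma,v_\rho^\sigma$. Then $f_j(y)=f_j^\sigma(x)\ge0$ for all $j\in J_\sigma$, so $y=0$. This proves
$$P\cap\mathbb L=W\times\{0,1\}^s .$$

**Step 2: functions that cut the holes.** Fix a row $j$. There is a rational linear $f$ with $f(\xi_\rho)\ge r_\rho$ for all $\rho$ of the same class as $j$. This follows from (P2) by scaling, and it is clear for the classes $\circ_1,\circ_2$.

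For these $\rho$, change the values of $f^1$ to $-1$ on $Z_\rho$ and to $f(\xi_\rho)-r_\rho$ at $v_\rho^1$. The resulting function $\tilde f$ still satisfies (2). Put
$$
G_j(x,\eta)=\tilde f(x)+\sum_{\alpha:\,(h_j)_\alpha=0}\eta_\alpha+\sum_{\alpha:\,(h_j)_\alpha=1}(1-\eta_\alpha).
$$
On $\{0,1\}^s$, the two sums add up to the Hamming distance from $h_j$. Hence $G_j\ge0$ on $X$ and $G_j=-1$ on $H_j$.

**Step 3: perturbation.** For every $\varepsilon>0$, the $k$ inequalities
$$F_j+\varepsilon G_j\ge0\tag{4}$$
hold on $X$ and cut all holes.

Since $P$ is nonempty and bounded, the minimum of the linear parts of the $F_j$ is negative on the unit sphere. There is therefore $c>0$ with
$$\min_jF_j(\zeta)\le-c(1+\|\zeta\|)$$
for all $\zeta$ of large norm. After decreasing $c$, this also holds at the finitely many remaining points of $\mathbb L\setminus P$. Moreover, $|G_j(\zeta)|\le C(1+\|\zeta\|)$ for some $C>0$ and all $j,\zeta$. For rational $\varepsilon\in(0,c/C)$, the system (4) thus cuts all of $\mathbb L\setminus P$. It is a rational relaxation of $X$ with $k$ inequalities.

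Finally, suppose the family is not covering. In Step 1, add the inequality $f^1(x)\ge0$, where $f=-\deg$ on $\Lambda_{\mathbb R}$. It holds on $W$ and cuts all of $Y$. Leave it unperturbed in Step 3. The same proof gives $\operatorname{rc}_{\mathbb Q}(X)\le k+1$. ∎

## 3. Encoding a Diophantine equation

Let $D\in\mathbb Z[x_1,\dots,x_\nu]$ with $\nu\ge1$. An integer vector is a zero of $D$ exactly when $\Phi=1-D^2$ is positive there. Write
$$\Phi=\kappa+\sum_{m\in M^+}m-\sum_{m\in M^-}m,$$
where $\kappa\in\mathbb Z$ and $M^\pm$ are lists of nonconstant monomials with coefficient $1$, with repetitions allowed. Append $(x_1\cdots x_\nu)^3$ to both lists.

Write each monomial as an ordered product of variables. Let $A$ be the set of all *occurrences* of variables in $M^-$, and let $B$ be the set of all occurrences in $M^+$. These sets are disjoint, every variable occurs in both, and $|A|\ge3$. Denote the last occurrence in a monomial $m$ by $\operatorname{last}(m)$.

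### 3.1. The covering problem

Put
$$I=A\sqcup B\sqcup\{0\},\qquad L=I\times\{1,2\},\qquad T=A\sqcup B\sqcup L .$$
We call the elements of $I$ *axes* and those of $T$ *tests*. Each test $t$ has an axis $\operatorname{ax}(t)$. For $t\in A\cup B$, put $\operatorname{ax}(t)=t$. For each $i\in I$, choose two different elements $\operatorname{ax}(i,1)$ and $\operatorname{ax}(i,2)$ of $A\setminus\{i\}$. Write
$$p_t(n)=p_t+nu_{\operatorname{ax}(t)},\qquad q_t=p_t(1).$$

The set $J$ indexes the functions in the following table. Each function has a set of *descending axes*, and each test has one *owner*.

| Function | Descending axes | Tests it owns |
|---|---|---|
| $e$ | $B$ | $A$ |
| $g$ | $A$ | $B$ |
| the *cap* $f_\ell$, for $\ell=(i,\sigma)\in L$ | $\{i\}$ | $\{\ell\}$ |

The function $e$ will evaluate $\Phi$, and $g$ will compare occurrences of the same variable. The caps make the family bounding and cut the points of $Y$ that lie off the test rays. The tests in $L$ prevent the caps from interfering with $e$ and $g$.

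Each condition below has the form $f(\xi)>0$. It is an instruction to put $\xi$ in the list of the function $f$.

*Conditions on every function $f$ in the table:*

- (S1) $f(-u_i)>0$ for each descending axis $i$ of $f$, and $f(u_i)>0$ for each other axis.
- (S2) $f(q_t)>0$ for each test $t$ that $f$ does not own.

*Conditions on the cap $f_\ell$, where $\ell=(i,\sigma)$:*

- (C1) $f_\ell(2u_{\operatorname{ax}(\ell)}+u_i)>0$.
- (C2) $f_\ell(2p_\ell+q_t)>0$ for each test $t$ with $\operatorname{ax}(t)=i$.

*Conditions on $g$:*

- (G1) $g(u_0+u_a)>0$ for $a\in A$, and $g(u_b-u_0)>0$ for $b\in B$.
- (G2) $g(q_\ell+p_b)>0$ for $\ell\in L$ and $b\in B$.
- (G3) $g(q_a+p_b+u_0)>0$ whenever $a\in A$ and $b\in B$ are occurrences of the same variable.

*Conditions on $e$:*

- (E1) For each monomial of $M^-$, with occurrences $a_1,\dots,a_r$: $e(u_{a_1}-u_0)>0$, and $e(u_{a_{h+1}}+p_{a_h})>0$ for $1\le h<r$.
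- (E2) For each monomial of $M^+$, with occurrences $b_1,\dots,b_r$: $e(u_{b_1}+u_0)>0$, and $e(u_{b_{h+1}}+q_{b_h})>0$ for $1\le h<r$.
- (E3) $e\big(\kappa u_0+\sum_{m\in M^+}q_{\operatorname{last}(m)}+\sum_{m\in M^-}p_{\operatorname{last}(m)}\big)>0$.

All listed vectors have nonnegative degree, so (P1) holds.

To check (P2), give a function the value $-1$ on its descending axes, the value $2$ on $u_0$ if that axis is not descending, and the value $3$ on the other $u_i$. This satisfies all its conditions of degree zero. A sufficiently large common value on the $p_t$ satisfies the remaining ones.

### 3.2. A covering family gives a zero

**Lemma 8.** If there is an admissible covering family, then $D$ has a zero in positive integers.

*Proof.* Fix a test $t$, and let $o$ be its owner. By (S2) and the covering property, $o$ cuts $q_t$. By (S1), $o(u_{\operatorname{ax}(t)})>0$. So there is a largest integer $n_t\ge1$ such that $o$ cuts $p_t(n_t)$, and
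$$-o(p_t)>n_t\,o(u_{\operatorname{ax}(t)}).\tag{5}$$

Some other function $f$ cuts $p_t(n_t+1)=q_t+n_tu_{\operatorname{ax}(t)}$. We say that such a function *closes* $t$. Since $f(q_t)>0$, the axis of $t$ is descending for $f$, and
$$0<f(q_t)<n_t\,|f(u_{\operatorname{ax}(t)})|.\tag{6}$$

Put $\gamma=g(u_0)>0$. From (G1), (5) and (6) we obtain
$$-g(p_b)>n_b\gamma\quad(b\in B),\qquad g(q_t)<n_t\gamma\quad\text{if $g$ closes $t$}.\tag{7}$$

**The caps.** Suppose the cap $f_\ell$, with $\ell=(i,\sigma)$, closes $t$. Then $\operatorname{ax}(t)=i$. Applying (6), (C2), (5) and (C1) in turn gives
$$
n_t|f_\ell(u_i)|>f_\ell(q_t)>-2f_\ell(p_\ell)>2n_\ell f_\ell(u_{\operatorname{ax}(\ell)})>n_\ell|f_\ell(u_i)| .
$$
Thus $n_t>n_\ell$.

Choose $\ell^*\in L$ with $n_{\ell^*}$ minimal. By what we just proved, no cap closes $\ell^*$. Nor does $e$, since $\operatorname{ax}(\ell^*)\in A$. So $g$ closes $\ell^*$, and (G2) and (7) give $n_{\ell^*}>n_b$ for every $b\in B$. Consequently,
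$$\text{if a cap closes $t$, then } n_t>n_b\text{ for every }b\in B.\tag{8}$$
In particular, no cap closes a test $b\in B$. Hence $e$ closes every $b\in B$.

**Comparison.** Let $a\in A$ and $b\in B$ be occurrences of the same variable. If a cap closes $a$, then $n_a>n_b$ by (8). Otherwise $g$ closes $a$, and (G3) and (7) give $(n_a-n_b+1)\gamma>0$. As $n_a$ and $n_b$ are integers, $n_a\ge n_b$ in both cases.

Give each variable the largest value $n_b$ among its occurrences $b\in B$. This defines a positive integer vector $x$. Writing $x(t)$ for the value of the variable at the occurrence $t$, we have
$$x(a)\le n_a\quad(a\in A),\qquad n_b\le x(b)\quad(b\in B).\tag{9}$$

**Evaluation.** Scale $e$ so that $e(u_0)=1$. Let $m\in M^-$ have occurrences $a_1,\dots,a_r$. By (E1) and (5),
$$e(u_{a_1})>1,\qquad -e(p_{a_h})>n_{a_h}e(u_{a_h}),\qquad e(u_{a_{h+1}})>-e(p_{a_h}).$$
Induction gives $-e(p_{a_r})>n_{a_1}\cdots n_{a_r}\ge m(x)$.

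Let $m\in M^+$ have occurrences $b_1,\dots,b_r$. By (E2) and (6),
$$|e(u_{b_1})|<1,\qquad e(q_{b_h})<n_{b_h}|e(u_{b_h})|,\qquad |e(u_{b_{h+1}})|<e(q_{b_h}).$$
Induction gives $e(q_{b_r})<n_{b_1}\cdots n_{b_r}\le m(x)$.

Substituting these bounds in (E3) yields $\Phi(x)>0$. Hence $D(x)=0$. ∎

### 3.3. A zero gives a covering family

**Lemma 9.** There is always a rational, weakly admissible, bounding family. If $D$ has a zero in positive integers, the family can be chosen to be covering.

*Proof.* **The caps.** Let $Q$ be a positive integer. For $\ell=(i,\sigma)$, put $f_\ell(u_i)=-2$ and $f_\ell(u_{\operatorname{ax}(\ell)})=1$, and let $f_\ell$ vanish on the other axes. Put
$$
f_\ell(p_t)=\begin{cases}-(Q+1)&\text{if }t=\ell,\\ 2Q+4&\text{if }\operatorname{ax}(t)=i,\\ 0&\text{otherwise.}\end{cases}
$$
The first two cases are disjoint because $\operatorname{ax}(\ell)\ne i$. Conditions (S1) and (S2) hold weakly, and the left sides of (C1) and (C2) are zero.

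Let $y=\sum y_iu_i\ne0$ have nonnegative coordinates, and let $y_i$ be a largest one. Then
$$f_{(i,\sigma)}(y)=-2y_i+y_{\operatorname{ax}(i,\sigma)}<0\qquad(\sigma=1,2).$$
So every family with these caps is bounding. Taking $e=g=0$ proves the first assertion.

Now let $x$ be a zero of $D$ in positive integers, and take $Q=2+\max\{x_1,\dots,x_\nu\}$.

**The function $g$.** For $a\in A$, $b\in B$ and $\ell\in L$, put
$$g(u_0)=g(u_b)=1,\qquad g(u_a)=-1,$$
$$g(p_a)=x(a)+\tfrac12,\qquad g(p_b)=-x(b)-\tfrac12,\qquad g(p_\ell)=Q .$$
Conditions (S1), (S2) and (G2) hold, and the left sides of (G1) and (G3) are zero.

**The function $e$.** Since $\Phi(x)=1$, there is a rational $\delta\in(0,1)$ with
$$\kappa+\sum_{m\in M^+}m(x-\delta\mathbf 1)-\sum_{m\in M^-}m(x+\delta\mathbf 1)>0.\tag{10}$$
Put $e(u_0)=1$, and $e(p_\ell)=0$ for $\ell\in L$. Along each monomial of $M^-$ and of $M^+$, respectively, put
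$$e(u_{a_h})=\prod_{h'<h}\big(x(a_{h'})+\delta\big),\qquad e(p_{a_h})=-\prod_{h'\le h}\big(x(a_{h'})+\delta\big),$$
$$e(u_{b_h})=-\prod_{h'<h}\big(x(b_{h'})-\delta\big),\qquad e(q_{b_h})=\prod_{h'\le h}\big(x(b_{h'})-\delta\big).$$
This defines $e$ on a basis. Conditions (S1) and (S2) hold, the left sides of (E1) and (E2) are zero, and (E3) is (10). So the family is weakly admissible.

**Points on the test rays.** For $a\in A$, $b\in B$ and $\ell\in L$,
$$
\begin{aligned}
e(p_a(n))&=(n-x(a)-\delta)\,e(u_a), & g(p_a(n))&=x(a)+\tfrac12-n,\\
g(p_b(n))&=n-x(b)-\tfrac12, & e(p_b(n))&=(x(b)+1-\delta-n)\,|e(u_b)|,\\
f_\ell(p_\ell(n))&=n-Q-1, & g(p_\ell(n))&=Q-n .
\end{aligned}\tag{11}
$$
The left column is negative for the integers $n\le x(a)$, $n\le x(b)$ and $n\le Q$, respectively. The right column is negative for all larger integers. So every $p_t(n)$ is cut.

**The other points of $Y$.** Let $p_t+y\in Y$ have $y_i>0$ for some $i\ne\operatorname{ax}(t)$, and choose such an $i$ with $y_i$ maximal. Choose $\sigma$ with $\operatorname{ax}(i,\sigma)\ne\operatorname{ax}(t)$. Then $f_{(i,\sigma)}(p_t)\le0$ and $y_{\operatorname{ax}(i,\sigma)}\le y_i$. Hence $f_{(i,\sigma)}(p_t+y)\le-y_i<0$. The family is covering. ∎

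### 3.4. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Apply Proposition 4 to the covering problem of Section 3.1. By Lemma 9,
$$k\le\operatorname{rc}(X)\le\operatorname{rc}_{\mathbb Q}(X)\le k+1,$$
and $\operatorname{rc}_{\mathbb Q}(X)=k$ if $D$ has a zero in positive integers. By Lemma 8, $\operatorname{rc}(X)>k$ if it has none. ∎

*Proof of Theorem 2.* Choose $D$ as in (1), and fix occurrences $a\in A$ and $b\in B$ of $x_1$. For $n\ge1$, add to the covering problem the two conditions
$$e(q_a+nu_a)>0,\qquad e(p_b+nu_b)>0.\tag{12}$$
Both vectors have degree $1$, so (P1) and (P2) still hold.

Consider the proof of Lemma 8. The first condition says $e(p_a(n+1))>0$, so $n_a\le n$. The second says $e(p_b(n))>0$. Since $e$ closes $b$, this gives $n_b\ge n$. By (9), the zero constructed there has $x_1=n$.

Conversely, suppose the zero in Lemma 9 has $x_1=n$. Then (11) shows that the function $e$ constructed there satisfies (12).

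Thus an admissible covering family can exist only if $n\in S$. If $n\in S$, there is a rational, weakly admissible family that is bounding and covering. The first assertion of Lemma 9 holds for every $n$, since it uses $e=0$.

Now carry out the construction of Section 2 with $n=0$ in (12), and apply Remark 7 to the two vectors in (12). After reordering the coordinates, this gives sets $X_n$ of the stated form, with $d$ and $k$ independent of $n$. They have relaxations, so they are lattice-convex. Their relaxation complexities follow as in Theorem 1. ∎

## 4. Algebraic coefficients suffice

We give every real relaxation a finite certificate, and then replace its coefficients by algebraic numbers for which the same certificate is valid. The certificate follows the branching method of Lenstra [10]. See also Khachiyan and Porkolab [9] for integer programming with irrational data.

We use Tarski's quantifier elimination and decision procedure [6]. We also use Khinchin's flatness theorem (see [8]): for each $m$ there is a constant $\omega_m$ such that every convex body $C\subseteq\mathbb R^m$ without integer points satisfies $\max_{C}c\cdot x-\min_{C}c\cdot x\le\omega_m$ for some nonzero $c\in\mathbb Z^m$.

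**Lemma 10.** Let $P\subseteq\mathbb R^m$, $m\ge1$, be a full-dimensional polyhedron with finitely many integer points. Then some nonzero integer linear form is bounded on $P$.

*Proof.* For a large integer $M$, some coset of $M\mathbb Z^m$ in $\mathbb Z^m$ misses $P$. For every large $R$, flatness gives a nonzero integer form $c_R$ that varies by at most $M\omega_m$ on $P\cap[-R,R]^m$. These bodies contain a fixed ball, so there are only finitely many possible $c_R$. One of them occurs for arbitrarily large $R$, and it is bounded on $P$. ∎

**Lemma 11.** Let $\Sigma\subseteq\mathbb R^n$ be a semialgebraic set defined over $\mathbb Q$, and let $\theta\in\Sigma$. There is $\theta'\in\Sigma$ with algebraic coordinates such that
$$c\cdot\theta'=0\iff c\cdot\theta=0\qquad\text{for all }c\in\mathbb Q^n .$$

*Proof.* Intersect $\Sigma$ with the smallest rational linear subspace containing $\theta$. Then the implication from right to left holds for every $\theta'\in\Sigma$. If $\theta$ is algebraic, we are done. Otherwise let $\tau\in\mathbb R^m$ be a transcendence basis of $\mathbb Q(\theta)$.

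We use the following observation twice. Suppose a set is described by sign conditions on finitely many polynomials, and none of the nonzero ones vanishes at a given point of the set. Then the set contains a neighbourhood of that point.

Each $\theta_i$ is a simple root of $P_i(\tau,\cdot)$ for some rational polynomial $P_i$. The analytic implicit function theorem gives an open rational box $\Omega\ni\tau$ and an open rational interval around each $\theta_i$ with the following property: for $t\in\Omega$, the polynomial $P_i(t,\cdot)$ has exactly one root $\psi_i(t)$ in that interval, and $\psi_i$ is analytic. The map $\psi=(\psi_1,\dots,\psi_n)$ is semialgebraic over $\mathbb Q$, and $\psi(\tau)=\theta$. By the observation, $\psi^{-1}(\Sigma)$ contains a neighbourhood of $\tau$. Shrink $\Omega$ so that $\psi(\Omega)\subseteq\Sigma$.

By quantifier elimination, the set
$$\{(c,t)\in\mathbb R^n\times\Omega:\ c\cdot\psi(t)=0\}$$
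is described by sign conditions on finitely many rational polynomials. Choose an integer $\Delta\ge2$ larger than all their degrees, and a real algebraic number $\alpha$ of degree at least $\Delta^m$. Choose $\tau'\in\Omega$ with $\tau'_i\in\alpha^{\Delta^{i-1}}+\mathbb Q$ for all $i$.

No nonzero rational polynomial in $t$ of degree less than $\Delta$ vanishes at $\tau'$. Indeed, after a rational translation of the variables, its monomials evaluate to distinct powers of $\alpha$ with exponents below $\Delta^m$.

The point $\theta'=\psi(\tau')\in\Sigma$ is algebraic. Suppose $c\in\mathbb Q^n$ and $c\cdot\theta'=0$. Substitute $c$ into the describing polynomials. By the observation, $c\cdot\psi$ vanishes near $\tau'$. By analyticity it vanishes on $\Omega$, so $c\cdot\theta=0$. ∎

*Proof of Theorem 3.* The equations of any relaxation can be replaced by rational equations for $\operatorname{aff}X$. Let $P$ be the polyhedron defined by inequalities $a_i\cdot x\le b_i$ for $1\le i\le k$, and let $\theta$ list their coefficients.

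For a rational affine subspace $E$, possibly empty, define a *certificate for $E$* recursively as one of the following.

1. The true statement $E\cap\mathbb Z^d\subseteq X$, or the true statement $P\cap E=\varnothing$.
2. A vector $c\in\mathbb Z^d$ and an integer $M\ge0$ such that $|c\cdot x|\le M$ on $P\cap E$, together with certificates for $E\cap\{c\cdot x=m\}$ for $m=-M,\dots,M$.
3. An index $i$ such that $a_i\cdot x=b_i$ on $P\cap E$, together with a certificate for
$$E'=\operatorname{aff}\{x\in E\cap\mathbb Q^d:\ a_i\cdot x=b_i\}.$$

A certificate is a finite tree, and it proves that $P\cap E\cap\mathbb Z^d\subseteq X$.

Conversely, whenever this inclusion holds there is a certificate. We argue by induction on $\dim E$. If $E$ has no integer point, misses $P$, or is a single point, use type 1. Otherwise there are two cases.

- If $P\cap E$ is full-dimensional in $E$, apply Lemma 10 in the affine lattice $E\cap\mathbb Z^d$. This gives an integer form that is nonconstant on $E$ and bounded on $P\cap E$. Use type 2.
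- If not, some inequality is tight on $P\cap E$ but not on all of $E$. Use type 3.

In both cases the new subspaces have smaller dimension.

Now start from a relaxation with $k=\operatorname{rc}(X)$ inequalities, and fix a certificate for $\operatorname{aff}X$, with all its subspaces. The condition $X\subseteq P$ and the finitely many assertions about the sets $P\cap E$ are first-order conditions on $\theta$ with rational coefficients. They define a semialgebraic set $\Sigma\ni\theta$ over $\mathbb Q$. Let $\theta'$ be given by Lemma 11.

For rational $x$, the expression $a_i\cdot x-b_i$ is a rational linear form in $\theta$. So the subspaces $E'$ in the steps of type 3 are the same for $\theta'$ as for $\theta$. The certificate remains valid, and $\theta'$ defines an algebraic relaxation of $X$ with $k$ inequalities.

Finally, for algebraic coefficients a proposed certificate can be checked by an algorithm. Tarski's procedure decides the assertions about $P\cap E$. The subspace $E'$ is found by expanding $a_i,b_i$ in a $\mathbb Q$-basis of a number field. The set $E\cap\mathbb Z^d$ is found by solving linear equations over $\mathbb Z$. Enumerating algebraic systems that hold on $X$, together with proposed certificates, therefore enumerates exactly the pairs with $\operatorname{rc}(X)\le k$. ∎

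## 5. Consequences

Whether a given rational system is a relaxation of a given finite set can be decided by integer linear programming. We use this fact throughout the next proof.

**Corollary 12.**

1. Both $\{(X,k):\operatorname{rc}(X)\le k\}$ and $\{(X,k):\operatorname{rc}_{\mathbb Q}(X)\le k\}$ are many-one complete among the recursively enumerable sets.
2. No algorithm decides, given a rational inequality system whose integer solutions are all $0/1$ vectors, whether some system with fewer inequalities has the same integer solutions.
3. There is no computable function $\varphi$ such that every full-dimensional $X\subseteq\{0,1\}^d$ has a relaxation with $\operatorname{rc}_{\mathbb Q}(X)$ inequalities and integer coefficients of absolute value at most $\varphi(d)$.
4. If ZFC is consistent, there are $X\subseteq\{0,1\}^d$ and $k$ such that $\operatorname{rc}(X)>k$ is true but not provable in ZFC.

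*Proof.* (1) Both sets are hard by Theorem 2. The first is recursively enumerable by Theorem 3, and the second by enumerating rational systems.

(2) For the sets of Theorem 1, a rational relaxation with $k+1$ inequalities can be found by search. A smaller relaxation exists exactly when $D$ has a zero in positive integers.

(3) Such a bound would let us compute $\operatorname{rc}_{\mathbb Q}$ for the sets of Theorem 1 by a finite search.

(4) For a set from Theorem 1, search simultaneously for a rational relaxation with $k$ inequalities and for a ZFC proof of $\operatorname{rc}(X)>k$. A rational relaxation can be verified in ZFC, so by consistency the two searches cannot both succeed. If one of them always succeeded, Hilbert's tenth problem would be decidable. So both fail for some $X$, and then $\operatorname{rc}(X)=k+1$ by Theorem 1. ∎

The real and rational complexities agree in Theorems 1 and 2. Hence those theorems also hold when the coefficients are restricted to any subfield of $\mathbb R$, a variant proposed in [1].

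We have not tried to minimize the dimension in Theorem 2. The least dimension in which relaxation complexity is uncomputable remains unknown; by [5], it is at least $4$.
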